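\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, enumerate}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\newtheorem{Exa}[subsection]{Example}
\newtheorem{Rmk}[subsection]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rem}{rem}

\begin{document}

\title[Unipotent group schemes over regular bases]
{The Dolgachev--Weisfeiler problem for unipotent group schemes over regular bases and valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

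\begin{abstract}
We construct a smooth affine group scheme over the affine plane in characteristic $p$ whose fibers are all isomorphic to $\Ga^2$ and whose underlying scheme is not locally an affine plane.
Such a group exists over every noetherian $\Fp$-algebra of dimension at least two.
As one application, we obtain stably free modules which are not free over the ring of additive polynomials with coefficients in $\Fp[x,y]$.
In the positive direction, we prove that split unipotent group schemes and their homogeneous spaces are affine spaces over every valuation ring, and hence locally affine spaces after a blow-up of the base.
\end{abstract}

\maketitle

\section{Introduction}
A basic problem in affine algebraic geometry is to decide when a family of affine spaces is locally trivial.
Let $S$ be a normal noetherian integral scheme, and let $X\to S$ be a flat affine morphism of finite type whose fiber over each point $s$ is isomorphic to $\A^n_{\kappa(s)}$.
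Weisfeiler and Dolgachev conjectured that $X$ is isomorphic to $\A^n$ locally for the Zariski topology of $S$ (\cite[\S 3.8]{WD}; see also the introduction of \cite{KM}).
The conjecture is true if $n=1$ (\cite{KM}), and if $n=2$ and $S$ is the spectrum of a discrete valuation ring containing $\mathbb{Q}$ (\cite{Sa}).
It is false in general.
Asanuma found counterexamples with $n=2$ over discrete valuation rings of positive residue characteristic (\cite{As}), and complex counterexamples with $n=3$ are given in the recent preprint \cite{OAI}.

The conjecture arose from the case in which $X$ is a group scheme, so that the fibers are split unipotent groups.
This case behaves much better.
In characteristic zero it is settled by Lie theory.
Over a discrete valuation ring, it was proved in \cite{WD} under additional hypotheses (see also the survey \cite{To}), by Waterhouse for commutative groups (\cite{W1}), and by Waterhouse for all groups (\cite{W2}).
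In particular, Asanuma's examples carry no group structure.
To our knowledge, the problem for group schemes has remained open over regular bases of dimension at least two.

In this paper, we give a negative answer in every positive characteristic.

\begin{Thm}[Example \ref{plane}]\label{introA}
Let $p$ be a prime, and let $G\subset \Ga^3$ be the group scheme over $\Fp[x,y]$ defined, in coordinates $z,u,w$, by
\[
w=z^p+yu+x^{p^2-p+1}u^p+xy^{p^3-p^2-p}w^{p^3}.
\]
Then $G$ is smooth, and each of its fibers is isomorphic to $\Ga^2$.
There is no field $k$ of characteristic $p$ for which $G$ becomes isomorphic to $\A^2$ as a scheme over $k[[x,y]]$.
\end{Thm}

For $p=2$ the equation is $w=z^2+yu+x^3u^2+xy^2w^8$.
The same construction works over any base of dimension at least two.
Together with Waterhouse's theorem, it determines all normal affine bases of characteristic $p$ over which the conjecture holds for groups.

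\begin{Thm}[Theorem \ref{general} and Corollary \ref{normal}]
Let $R$ be a noetherian $\Fp$-algebra with $\dim R\geq 2$.
Then some smooth affine $R$-group with all fibers isomorphic to $\Ga^2$ is not Zariski locally an affine plane.
Consequently, the conjecture holds for all group schemes over a normal noetherian domain of characteristic $p$ if and only if its dimension is at most one.
\end{Thm}

These groups satisfy $G\times\Ga\cong\Ga^3$.
It follows that the analogue of the Quillen--Suslin theorem fails for the ring $\Fp[x,y]\{\tau\}$ of additive polynomials (Corollary \ref{module}).

We explain the idea briefly.
Over the fraction field $K$ of the base, $G$ has coordinates $s,t$, and $w$ is a multiple of the polynomial $\Phi=t^p+ys+xs^p$.
The curve $\Phi=0$ is one of Russell's nontrivial forms of the affine line (\cite{Ru}).
For a suitable Gauss norm on $K[s,t]$, this prevents the leading form of $\Phi$ from dividing the leading form of any coordinate.
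So the norm of a coordinate can be read off on any curve close to $\Phi=0$.
One such curve maps to $G$ away from $x=0$, and another maps to $G$ away from $y=0$.
Comparing the two shows that every coordinate lying in $\cO(G)$ has norm at most $1$.
But $w$ has norm greater than $1$.

Passing to the leading part of an additive group action is a well-known technique, for which we refer to \cite{DHM} and \cite{Gu}.
Our change of variables is an additive analogue of the one behind the V\'en\'ereau-type polynomials of \cite{Le}.

Our second result shows that the obstruction disappears after a blow-up.
It holds in all characteristics, and it applies to homogeneous spaces with arbitrary stabilizers.

\begin{Thm}[Theorem \ref{valuation} and Corollary \ref{blowup}]
Let $G$ be a smooth affine group scheme over a ring $R$ with split unipotent fibers, and let $X$ be a smooth affine $R$-scheme which is fiberwise homogeneous under $G$.
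If $R$ is a valuation ring, then $X$ is an affine space over $R$.
If $R$ is a noetherian domain, then $X$ is Zariski locally an affine space after a blow-up of $\Spec R$.
\end{Thm}

When $X=G$ and $R$ is a discrete valuation ring, this is the theorem of \cite{W2}.
We follow Waterhouse's strategy of combining N\'eron blow-ups with simple changes of variables in the special fiber.
The new points are to straighten orbits rather than subgroups, and to make the process terminate when the valuation is not discrete.
The latter is what the statement on blow-ups requires.

The plan of the paper is the following.
Section 2 fixes the notations.
We construct the counterexamples in Section 3 and treat valuation rings in Section 4; these two sections are independent.
Section 5 contains the applications and the example over the affine plane.

\section{Notations}
\subsubsection{} We write $\cO(X)$ for the coordinate ring of an affine scheme $X$.
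A \textit{frame} of an affine $R$-scheme $X$ is a tuple $(x_1,\dots,x_n)$ of functions defining an isomorphism $X\cong\A^n_R$.
A member of a frame is a \textit{coordinate}.
Two frames are \textit{tamely equivalent} if one is obtained from the other by a sequence of permutations and substitutions $x_i\mapsto x_i+f$, where $f$ is a polynomial in the other members.
Such substitutions lift along any surjection of rings.

\subsubsection{} A smooth connected affine group over a field is \textit{split unipotent} if it has a central series with quotients isomorphic to $\Ga$.
We use three standard facts.
\begin{itemize}
\item An affine group is split unipotent if and only if its underlying scheme is an affine space (Lazard; \cite[IV, \S 4, 4.1]{DG}).
\item Quotients of split unipotent groups are split unipotent (\cite[15.4]{Bo}).
\item A nonempty variety on which a split unipotent group acts transitively has a rational point (Rosenlicht; \cite[15.11]{Bo}).
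\end{itemize}
Transitivity always refers to geometric points.

\subsubsection{} A \textit{fiberwise split} $R$-group is a smooth affine $R$-group scheme whose fibers are split unipotent.
A \textit{homogeneous space} under such a group $G$ is a smooth affine $R$-scheme $X$ with an action of $G$ such that all fibers of $X$ are nonempty and the action on each of them is transitive.

\subsubsection{} If $R$ is an $\Fp$-algebra, $R\{\tau\}$ is the ring of additive polynomials over $R$ under composition.
Thus $\tau a=a^p\tau$ for $a\in R$.

\section{Group schemes which are not affine planes}

\subsection{Construction of $G$}\label{construction}
Let $R$ be an $\Fp$-algebra.
Let $x,y,c\in R$, and assume that some power of $c$ lies in $xR$.
Define additive polynomials in a variable $w$ by
\[
h_0=0,\qquad h_{j+1}=-y^{p-2}(w^p+ch_j^p).
\]
Then $h_1-h_0=-y^{p-2}w^p$ and $h_{j+1}-h_j=-y^{p-2}c\,(h_j-h_{j-1})^p$ for $j\geq1$.
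Hence $h_{j+1}-h_j$ is a multiple of $c^jw^{p^{j+1}}$ by an element of $R$.
We can therefore choose $j\geq 0$ and $\lambda\in xR$ such that
\[
y^2(h_j-h_{j+1})=x^p\lambda w^q,\qquad q=p^{j+1}.
\]
Put $\eta(w)=yh_j$. By the definition of $h_{j+1}$, this equality reads
\begin{equation}\label{eta}
y\eta(w)+c\,\eta(w)^p+y^pw^p=x^p\lambda w^q.
\end{equation}
Let $G$ be the closed subgroup of $\Ga^3$, with coordinates $z,u,w$, defined by
\begin{equation}\label{G}
w=z^p+yu+cx^{p^2-p}u^p+\lambda w^q.
\end{equation}
We also put
\[
s=\eta(w)+x^pu,\qquad t=yw+xz,\qquad \Phi(s,t)=t^p+ys+cs^p.
\]
It follows from \eqref{eta} that, in $R[z,u,w]$,
\begin{equation}\label{Phi}
\Phi(s,t)=x^p\bigl(z^p+yu+cx^{p^2-p}u^p+\lambda w^q\bigr).
\end{equation}

\begin{Lem}\label{fibers}
The group $G$ is smooth over $R$.
It is isomorphic to $\Ga^2$ over $R/xR$ by means of $(z,u)$, and over $R[1/x]$ by means of $(s,t)$.
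Over $R[1/x]$ we have $w=\Phi(s,t)/x^p$ on $G$.
\end{Lem}
\begin{proof}
The derivative of the right side of \eqref{G} with respect to $w$ is zero, so $(z,u):G\to\A^2_R$ is \'etale.
Modulo $x$, the equation becomes $w=z^p+yu$.
Over $R[1/x]$, the map $(z,u,w)\mapsto(s,t,w)$ is an automorphism of $\Ga^3$.
By \eqref{Phi}, it carries $G$ onto the graph of $\Phi/x^p$.
\end{proof}

\subsection{Construction of two curves}
Assume now that $R$ is a domain with fraction field $K$, and that $x,y\neq0$.
By Lemma \ref{fibers}, we have $\cO(G)\subset R[1/x][s,t]\subset K[s,t]$.
Our two curves are defined by $\Phi$ and by
\[
\Psi=\Phi-\frac{x^p}{y}\,t.
\]
Both polynomials are monic of degree $p$ in $t$.
For $f\in K[s,t]$, let $\rem_\Phi f$ and $\rem_\Psi f$ be the remainders of $f$ on division by them, as polynomials in $t$.

\begin{Lem}\label{curves}
If $f\in\cO(G)$, then $\rem_\Phi f$ has coefficients in $R[1/x]$ and $\rem_\Psi f$ has coefficients in $R[1/y]$.
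\end{Lem}
\begin{proof}
The first assertion is clear.
For the second, let $D=R[1/y][s,t]/(\Psi)$.
This is a free $R[1/y]$-module on the monomials $t^is^j$ with $i<p$.
In $D$, put $w=t/y$ and $e=s-\eta(w)$.
The relation $\Psi=0$ says that $y^pw^p+ys+cs^p=x^pw$.
Subtracting \eqref{eta}, we obtain
\[
e\,(y+ce^{p-1})=x^p(w-\lambda w^q).
\]
The factor $y+ce^{p-1}$ is a unit in $D/x^pD$, because $c$ is nilpotent there.
Hence $e=x^pu$ for some $u\in D$.
Cancelling $x^p$ gives $yu+cx^{p^2-p}u^p=w-\lambda w^q$.

Thus $(0,u,w)$ is a point of $G(D)$, at which the functions $s$ and $t$ take the values $s$ and $t$.
The natural map $R[1/x][s,t]\to D[1/x]$ therefore sends $\cO(G)$ into $D$.
This is the second assertion.
\end{proof}

\subsection{Construction of a Gauss norm}\label{gauss}
Suppose that $|\cdot|$ is a discrete non-Archimedean absolute value on $K$, that $c\neq0$, and that
\begin{equation}\label{conditions}
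|c|\notin|K^\times|^p,\qquad |y|\leq|c|\leq1,\qquad |x|^p<|y|\,|c|^{1-1/p}.
\end{equation}
Extend it to a multiplicative norm on $K[s,t]$ by
\[
\Bigl|\sum a_{ij}t^is^j\Bigr|=\max_{i,j}\,|a_{ij}|\,|c|^{i/p}.
\]
Then \eqref{conditions} gives
\begin{equation}\label{sizes}
|\Phi|=|c|,\qquad |\Phi-\Psi|<|c|,\qquad |w|=|c|/|x|^p>1.
\end{equation}

Write $\bar f$ for the leading form of $f\neq 0$ in the associated graded ring
\[
B=\bigoplus_{r>0}\{|f|\leq r\}/\{|f|<r\}=\kappa[\pi^{\pm1}][s,t].
\]
Here $\kappa$ is the residue field and $\pi$ is the leading form of a uniformizer.
We have $\bar c=c_0\pi^m$ with $c_0\in\kappa^\times$ and $p\nmid m$.
Moreover,
\[
\bar\Phi=\bar\Psi=t^p+y's+\bar cs^p,
\]
where $y'=\bar y$ if $|y|=|c|$, and $y'=0$ otherwise.

\begin{Lem}\label{leading}
If $f$ is a coordinate of $K[s,t]$, then $\bar\Phi$ does not divide $\bar f$.
\end{Lem}
\begin{proof}
Write $K[s,t]=K[f,g]$.
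Define a $K$-algebra homomorphism $\sigma:K[s,t]\to K[s,t][T]$ by $\sigma(f)=f$ and $\sigma(g)=g+T$.
Write
\[
\sigma(s)=s+\sum_{j\geq1}s_jT^j,\qquad \sigma(t)=t+\sum_{j\geq1}t_jT^j.
\]
The $s_j$ and $t_j$ are not all zero.
So there is a largest $\rho>0$ such that $|s_j|\rho^j\leq|s|$ and $|t_j|\rho^j\leq|t|$ for all $j\geq1$.
Give $K[s,t][T]$ the Gauss norm with $|T|=\rho$.

The map $\sigma$ does not increase norms.
Since setting $T=0$ recovers the identity, it preserves them.
It therefore induces an injective homomorphism $\bar\sigma:B\to B[T]$ which fixes $\kappa[\pi^{\pm1}]$ and $\bar f$.
By the choice of $\rho$, the larger of the $T$-degrees of $\bar\sigma(s)$ and $\bar\sigma(t)$ is an integer $d\geq1$.
Let $\alpha$ and $\beta$ be the coefficients of $T^d$ in these two polynomials.

Suppose that $\bar\Phi$ divides $\bar f$.
Then $\bar\sigma(\bar\Phi)$ divides $\bar\sigma(\bar f)=\bar f$ in the domain $B[T]$, so it has degree zero in $T$.
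Its coefficient of $T^{pd}$ is $\beta^p+\bar c\alpha^p$, which must vanish.
As $(\alpha,\beta)\neq(0,0)$, the element $\bar c=c_0\pi^m$ is a $p$-th power in $\kappa(\pi,s,t)$.
This contradicts $p\nmid m$.
\end{proof}

\begin{Cor}\label{remainders}
If $f$ is a coordinate of $K[s,t]$, then
\[
|\rem_\Phi f-\rem_\Psi f|<|\rem_\Phi f|=|f|.
\]
\end{Cor}
\begin{proof}
For any $h\in K[s,t]$, write $h=Q\Phi+\rem_\Phi h$.
Since $\bar\Phi$ is monic of degree $p$ in $t$, the leading forms of the two summands cannot cancel.
Hence $|h|=\max(|Q||c|,|\rem_\Phi h|)$.
The same holds for division by $\Psi$.

Take $h=f$.
If $|\rem_\Phi f|<|f|$, then $\bar f=\bar Q\bar\Phi$, contrary to Lemma \ref{leading}.
This proves the equality.
Next,
\[
\rem_\Psi f-\rem_\Phi f=\rem_\Psi\bigl(Q(\Phi-\Psi)\bigr).
\]
Its norm is at most $|Q||\Phi-\Psi|$, which is less than $|f|$ by \eqref{sizes}.
\end{proof}

\subsection{Comparison of the two curves}\label{setting}
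Let $k$ be a field of characteristic $p$, and let $R_0=k[[x_0,y_0]]$ have fraction field $K_0$.
Equip $K_0$ with the absolute value $|a|_0=2^{-\operatorname{ord}a}$, where $\operatorname{ord}$ is the order of a power series.
Let $R$ be a domain which contains $R_0$ and is finite over it, with fraction field $K$.
Let $|\cdot|_1,\dots,|\cdot|_r$ be the extensions of $|\cdot|_0$ to $K$.
They are discrete and bounded by $1$ on $R$.
Put $\|\alpha\|=\max_l|\alpha|_l$ for $\alpha\in K$.

\begin{Lem}\label{poles}
Let $\alpha\in R[1/x_0]$ and $\beta\in R[1/y_0]$.
If $\|\alpha-\beta\|<\|\alpha\|$, then $\|\alpha\|\leq1$.
\end{Lem}
\begin{proof}
Let $T^d+a_1T^{d-1}+\dots+a_d$ and $T^d+b_1T^{d-1}+\dots+b_d$ be the characteristic polynomials of $\alpha$ and $\beta$ over $K_0$.
Since $R_0$ is normal, we have $a_j\in R_0[1/x_0]$ and $b_j\in R_0[1/y_0]$.

Extend $|\cdot|_0$ to an algebraic closure of $K_0$.
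The $|\cdot|_l$ are its pullbacks along the $K_0$-embeddings of $K$.
The roots of the two polynomials are the images of $\alpha$ and $\beta$ under these embeddings, all counted with the same multiplicity.
It follows that
\[
\|\alpha\|=\max_j|a_j|_0^{1/j},\qquad |a_j-b_j|_0<\|\alpha\|^j\quad\text{for all }j.
\]
Choose $j$ with $|a_j|_0=\|\alpha\|^j$.
Then $a_j$ and $b_j$ have the same homogeneous part of lowest degree.
This part lies in $k[x_0^{\pm1},y_0]\cap k[x_0,y_0^{\pm1}]=k[x_0,y_0]$.
Its degree is therefore nonnegative, and $|a_j|_0\leq1$.
\end{proof}

\begin{Prop}\label{criterion}
In the setting of Section \ref{setting}, let $x$ and $y$ be positive powers of $x_0$ and $y_0$ respectively.
Let $c\in R$ be a nonzero element with a power in $xR$.
Assume that \eqref{conditions} holds for each of $|\cdot|_1,\dots,|\cdot|_r$.
Then the scheme $G$ of Section \ref{construction} is not isomorphic to $\A^2_R$.
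\end{Prop}
\begin{proof}
Extend each $|\cdot|_l$ to $K[s,t]$ as in Section \ref{gauss}.
Suppose that $\cO(G)=R[f,g]$.
Then $f$ and $g$ are coordinates of $K[s,t]$.
Write
\[
\rem_\Phi f=\sum\alpha_{ij}t^is^j,\qquad \rem_\Psi f=\sum\beta_{ij}t^is^j,
\]
and put $\mu=\max_l|f|_l$.
By Corollary \ref{remainders}, there is a pair $(i,j)$ such that
\[
\max_l|\alpha_{ij}|_l\,|c|_l^{i/p}=\mu,\qquad \max_l|\alpha_{ij}-\beta_{ij}|_l\,|c|_l^{i/p}<\mu.
\]
Put $\alpha=c^i\alpha_{ij}^p$ and $\beta=c^i\beta_{ij}^p$.
Then $\|\alpha-\beta\|<\mu^p=\|\alpha\|$.
By Lemma \ref{curves}, we have $\alpha\in R[1/x_0]$ and $\beta\in R[1/y_0]$.
Lemma \ref{poles} now gives $\mu\leq1$.

The same argument applies to $g$.
Hence every element of $R[f,g]$ has norm at most $1$ for each $l$.
But $w\in\cO(G)$ and $|w|_l>1$ by \eqref{sizes}, which is a contradiction.
\end{proof}

\begin{Thm}\label{general}
Let $R$ be a noetherian $\Fp$-algebra, and let $\fp$ be a prime ideal of height two.
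There are $x,y,c\in R$ such that the group $G$ of Section \ref{construction} is not isomorphic to $\A^2$ as a scheme over the completion of $R_\fp$.
This group is smooth and affine, and all its fibers are isomorphic to $\Ga^2$.
\end{Thm}
\begin{proof}
Let $R'$ be a two-dimensional quotient of the completion of $R_\fp$ by a minimal prime.
Choose $x_0,y_0\in R$ which form a system of parameters of $R_\fp$.
By Cohen's structure theorem, $R'$ is finite over a subring $k[[x_0,y_0]]$.
Let $v_1,\dots,v_r$ be the valuations of the fraction field of $R'$ given by Section \ref{setting}, each normalized to have value group $\mathbb{Z}$.
They are positive on the maximal ideal of $R'$.

By weak approximation, there are $\gamma_1,\gamma_2\in R'$ with $v_l(\gamma_1/\gamma_2)=1$ for all $l$.
Then $v_l(\gamma_1\gamma_2^{p-1})\equiv1\pmod p$.
The image of $R_\fp$ is dense in $R'$, and the elements of $R\setminus\fp$ become units in $R'$.
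So there is $\gamma\in R$ with $v_l(\gamma)\equiv1\pmod p$ for all $l$.

Put $c=x_0^p\gamma$.
Let $y$ be a large power of $y_0$, and then let $x$ be a large power of $x_0$.
Then a power of $c$ lies in $xR$, and \eqref{conditions} holds for every $l$.
By Proposition \ref{criterion}, $G_{R'}$ is not an affine plane.
The last assertion is Lemma \ref{fibers}.
\end{proof}

\section{Homogeneous spaces over valuation rings}
The purpose of this section is to prove the following theorem.

\begin{Thm}\label{valuation}
Let $V$ be a valuation ring, let $G$ be a fiberwise split $V$-group, and let $X$ be a homogeneous space under $G$.
Then $X\cong\A^n_V$ for some $n$.
\end{Thm}

We shall map $X$ to a sequence of affine spaces on which $G$ acts, each closer to $X$ than the previous one, and show that the sequence stops.
We first study the special fiber.

\subsection{Construction of triangular frames}
Let $U$ be a split unipotent group over a field $k$, acting on an affine $k$-scheme $X$.
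A frame $(x_1,\dots,x_n)$ is \textit{triangular} if, as functions of $(g,\xi)\in U\times X$,
\[
x_i(g\xi)-x_i(\xi)\in\cO(U)[x_1,\dots,x_{i-1}]\qquad\text{for all }i.
\]
In that case $U$ acts on each quotient $\A^i=\Spec k[x_1,\dots,x_i]$.
Note that if $X$ is a homogeneous space, then $\cO(X)^U=k$.
Hence, for any affine $k$-scheme $T$, a $U$-invariant function on $T\times X$ comes from $T$.

\begin{Lem}\label{exist}
Every homogeneous space $X$ under $U$ has a triangular frame.
\end{Lem}
\begin{proof}
Since $X$ has a rational point, $X=U/H$ for a subgroup scheme $H$.
We use induction on $\dim U$.
Let $C\cong\Ga$ be a central subgroup.
If $C\subset H$, replace $U$ by $U/C$.
Otherwise $X\to U/HC$ is a torsor under $C/(C\cap H)\cong\Ga$.
Its base has a triangular frame $(x_1,\dots,x_{n-1})$ by induction, and in particular the torsor is trivial.
Let $x_n:X\to\Ga$ be equivariant.
Then $x_n(g\xi)-x_n(\xi)$ is invariant under $C$, so $(x_1,\dots,x_n)$ is a triangular frame.
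\end{proof}

\begin{Lem}\label{exchange}
Let $X$ be a homogeneous space under $U$, and let $C\cong\Ga$ be a central subgroup which acts nontrivially.
Every triangular frame is tamely equivalent to a triangular frame in which $x_1,\dots,x_{n-1}$ are $C$-invariant and $x_n(t\xi)=x_n(\xi)+P(t)$ for $t\in C$, with $P$ a nonzero additive polynomial.
\end{Lem}
\begin{proof}
Let $i$ be the least index such that $x_i$ is not $C$-invariant.
By triangularity and centrality, $x_i(t\xi)-x_i(\xi)$ is a $U$-invariant function of $\xi$.
It is therefore a nonzero additive polynomial $P(t)$.
If $i=n$, we are done.
Otherwise we show how to increase $i$ by changing only $x_i$ and $x_{i+1}$.
We may work on the quotient $\A^{i+1}$.
Let $e$ be its last basis vector; translations along $e$ commute with $U$.

The finite group scheme $N=\ker P$ fixes $x_1,\dots,x_i$.
As above, for $t\in N$ the difference $x_{i+1}(t\xi)-x_{i+1}(\xi)$ is given by a homomorphism $N\to\Ga$.
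Represent it by a polynomial $Q(t)$ with $\deg Q<\deg P$.
The polynomial $Q(t+t')-Q(t)-Q(t')$ vanishes on $N\times N$ and has degree less than $\deg P$ in each variable.
So $Q$ is additive.

The action $\xi\mapsto t\xi-Q(t)e$ of $C$ is trivial on $N$.
It descends along $P$ to an action $\star$ of $\Ga$ which commutes with $U$ and with translations along $e$.
This action fixes $x_1,\dots,x_{i-1}$ and satisfies $x_i(t\star\xi)=x_i(\xi)+t$.
Replace $x_{i+1}$ by the $\star$-invariant function
\[
\xi\longmapsto x_{i+1}\bigl((-x_i(\xi))\star\xi\bigr),
\]
which differs from $x_{i+1}$ by a polynomial in $x_1,\dots,x_i$.

In the new frame, $C$ acts by adding $(P(t),Q(t))$ to $(x_i,x_{i+1})$.
Moreover, the translations in both $x_i$ and $x_{i+1}$ commute with $U$.
So the increments of these two coordinates under $U$ lie in $\cO(U)[x_1,\dots,x_{i-1}]$.
We may therefore interchange them, or add to one of them an additive polynomial in the other, without losing triangularity.
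If $P$ and $Q$ are both nonzero, such an operation cancels the leading term of one of larger or equal degree.
Repeating this, we reach $P=0$.
Now $x_i$ is $C$-invariant, as required.
\end{proof}

\begin{Cor}\label{invariants}
Let $U'$ be another split unipotent group, and let $X$ be a homogeneous space under $U\times U'$.
Every triangular frame is tamely equivalent to a triangular frame $(y_1,\dots,y_n)$ such that, for some $r$, the functions $y_1,\dots,y_r$ are $U$-invariant and $U$ acts transitively on the fibers of $(y_1,\dots,y_r)$.
\end{Cor}
\begin{proof}
We use induction on $\dim U$, taking $r=n$ if $U$ is trivial.
Let $C\cong\Ga$ be central in $U$.
If it acts trivially, pass to $U/C$.
Otherwise apply Lemma \ref{exchange}.
Then $C$ is transitive on the fibers of $X\to\A^{n-1}$, and we apply the induction hypothesis to the action of $(U/C)\times U'$ on $\A^{n-1}$.
\end{proof}

\begin{Prop}\label{straighten}
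Let $U$ act on $\A^n_k$, not necessarily transitively, and let $Z$ be the orbit of a rational point.
Every triangular frame is tamely equivalent to a frame $(z_1,\dots,z_m,u_1,\dots,u_{n-m})$ such that
\begin{enumerate}[\rm(a)]
\item $Z$ is the locus $u=0$;
\item $u_j(g\xi)-u_j(\xi)$ lies in the ideal $(u_1,\dots,u_{j-1})$ for each $j$;
\item $z$ restricts to a triangular frame of $Z$.
\end{enumerate}
\end{Prop}
\begin{proof}
We use induction on $n$.
Let $(z,u)$ be such a frame for the image $Z'$ of $Z$ in $\A^{n-1}$.
The locus $u=0$ in $\A^n$ is $Y=Z'\times\A^1$.
It is homogeneous under $U\times\Ga$, where $\Ga$ translates $x_n$, and $(z,x_n)$ is a triangular frame of $Y$.

Apply Corollary \ref{invariants} to $Y$, and perform the resulting substitutions on the functions $(z,x_n)$ on $\A^n$.
We obtain functions $y_i$ such that, after subtracting constants, $Z$ is defined in $Y$ by $y_1=\dots=y_r=0$.
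For $i\leq r$, the function $y_i(g\xi)-y_i(\xi)$ vanishes on $U\times Y$, so it lies in the ideal $(u)$.
Append $y_1,\dots,y_r$ to the list $u$, and take the remaining $y_i$ as the new list $z$.
\end{proof}

\subsection{Construction of the first chart}
Let $V$ have maximal ideal $\fm$ and residue field $k$.
We first assume that $V$ has finite rank, and prove the following statement by induction on the rank:
\[
(*)\qquad X\textit{ has a frame whose reduction modulo }\fm\textit{ is triangular for }G_k.
\]
In rank zero this is Lemma \ref{exist}.
In positive rank, let $\fp$ be the largest prime different from $\fm$.
Then $(*)$ holds over $V_\fp$.
Recall that $\fp V_\fp=\fp$, and that $aV$ has radical $\fm$ for each $a\in\fm\setminus\fp$.
Put $A=\cO(X)$.
From now on, a bar denotes reduction modulo $\fm$.

\begin{Def}
A \textit{chart} is a tuple $x=(x_1,\dots,x_n)$ of elements of $A$ such that
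\begin{enumerate}[\rm(i)]
\item $x$ is a frame of $X$ over $V_\fp$;
\item $x_i(g\xi)=F_i(g,x(\xi))$ for some $F_i\in\cO(G)[T_1,\dots,T_n]$;
\item $\bar F_i-T_i$ involves only $T_1,\dots,T_{i-1}$.
\end{enumerate}
\end{Def}
A chart defines an action of $G$ on $\A^n_V$, triangular on the special fiber, and an equivariant map $X\to\A^n_V$.

A chart exists.
Indeed, take a frame $x$ over $V_\fp$ as in $(*)$.
Its polynomials have the form $F_i=T_i+f_i+e_i$, where $f_i\in\cO(G)_\fp[T_1,\dots,T_{i-1}]$ and $e_i$ has coefficients in $\fp\cO(G)_\fp=\fp\cO(G)$.
Choose $a_1,\dots,a_n\in V\setminus\fp$ successively so that
\[
a_ix_i\in A,\qquad a_if_i(T_1/a_1,\dots,T_{i-1}/a_{i-1})\in\cO(G)[T_1,\dots,T_{i-1}].
\]
Rescaling keeps the coefficients of $e_i$ in $\fp\cO(G)$.
Hence $(a_1x_1,\dots,a_nx_n)$ is a chart.

\subsection{Construction of the next chart}
The next two lemmas replace the discreteness of the valuation.

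\begin{Lem}\label{basis}
Let $a\in\fm\setminus\fp$, and let $z_1,\dots,z_m\in A$ have algebraically independent images in $A/\fm A$.
Then $A/aA$ is a free $V/aV$-module, with a basis containing all monomials in $z$.
\end{Lem}
\begin{proof}
The maximal ideal of $V/aV$ consists of nilpotent elements.
So $V/aV$ is a filtered union of Artinian local subrings.
Over one of them, say $\Lambda$, the algebra $A/aA$ and the elements $z_i$ come from a smooth algebra $A_\Lambda$ (\cite[8.8.2 and 17.7.8]{EGA}).
The monomials in $z$ are linearly independent modulo the maximal ideal of $\Lambda$, so they extend to a basis of that reduction.
A flat module over an Artinian local ring is free on any lift of a basis of its reduction.
The lemma follows by base change.
\end{proof}

\begin{Lem}\label{best}
Let $z$ be as in Lemma \ref{basis}, and suppose that $(z,u)$ is a tuple in $A$ which is a frame over $V_\fp$.
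For each $j$ we can write
\[
u_j=f_j(z)+a_jw_j,\qquad f_j\in V[z],\quad a_j\in V\setminus\fp,\quad w_j\in A,\quad \bar w_j\notin k[\bar z].
\]
\end{Lem}
\begin{proof}
For some $d\in V\setminus\fp$, the derivation $\partial=d\cdot\partial/\partial u_j$ preserves $A$.
Choose $d'\in\fm\setminus\fp$ and put $b=dd'$.
Then $u_j\notin V[z]+bA$.
Otherwise, applying $\partial$ would give $d\in bA$, and hence $1\in d'A$.

Choose a basis of $A/bA$ consisting of the monomials in $z$ and further elements $e_\nu$.
Write $u_j\equiv f_j(z)+\sum a_\nu e_\nu \pmod{bA}$, a finite sum with $a_\nu\in V$.
Some $a_\nu$ is not divisible by $b$.
Let $a_j=a_{\nu_0}$ be one which divides all the others.
Then $a_j$ divides $b$ and is nonzero modulo $b$.
In particular $a_j\notin\fp$, and $u_j-f_j(z)=a_jw_j$ with $w_j\in A$.
The coefficient $\gamma$ of $e_{\nu_0}$ in $w_j$ satisfies $a_j(\gamma-1)=0$ in $V/bV$.
Thus $\bar\gamma=1$, and so $\bar w_j\notin k[\bar z]$.
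\end{proof}

For a chart $x$, let $E(x)=X_k\times_{\A^n_k}X_k$.
This is a closed subscheme of $X_k\times X_k$.

\begin{Prop}\label{next}
If a chart $x$ is not a frame of $X$, then there is a chart $x'$ with $E(x')\subsetneq E(x)$.
\end{Prop}
\begin{proof}
The image $Z$ of $X_k$ in $\A^n_k$ is the orbit of a rational point.
The map $X_k\to Z$ is faithfully flat, by generic flatness and homogeneity.

Suppose that $Z=\A^n_k$.
By the fiberwise criterion (\cite[11.3.10]{EGA}), $V[x]\to A$ is faithfully flat.
Then $A/V[x]$ is flat over $V$.
It is also a torsion module by (i), so it is zero and $x$ is a frame.
We may therefore assume that $Z\neq\A^n_k$.

Lift the substitutions of Proposition \ref{straighten} to $V$.
We obtain a tuple $(z,u)$ in $A$ which satisfies (i) and (ii), and such that (a), (b) and (c) hold on the special fiber of $\A^n_V$.
The list $u$ is nonempty, and $\bar u_j=0$ in $A/\fm A$.
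The $\bar z_i$ are algebraically independent, and $E(x)=X_k\times_ZX_k$.

Write $u_j=f_j(z)+a_jw_j$ as in Lemma \ref{best}.
Reducing modulo $\fm$ shows that $a_j\in\fm$ and $\bar f_j=0$.
So replacing $u_j$ by $u_j-f_j(z)$ preserves (i), (ii) and (a)--(c), and we may assume that $u_j=a_jw_j$.
Let $a=a_{j_0}$ be one of the $a_j$ which divides all the others.
Put
\[
v_j=u_j/a\in A,\qquad x'=(z,v).
\]

We check that $x'$ is a chart.
Condition (i) holds since $a\notin\fp$.
By (ii) for $(z,u)$, we can write
\[
u_j(g\xi)=F_{j0}(g,z)+\sum_{l\geq 1}F_{jl}(g,z)\,u_l+(\text{terms of degree at least $2$ in }u),
\]
with coefficients in $\cO(G)$.
Every $u_l$ lies in $aA$, so $F_{j0}(g,z)$ vanishes in $\cO(G)\otimes_V A/aA$.
By Lemma \ref{basis}, its coefficients lie in $a\cO(G)$.
Substituting $u=av$ and dividing by $a$, we see that $v_j(g\xi)$ is a polynomial in $(z,v)$ over $\cO(G)$.
The reduction of this polynomial is
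\[
\overline{a^{-1}F_{j0}}\,(g,z)+\sum_{l\geq 1}\bar F_{jl}(g,z)\,v_l.
\]
By (b), we have $\bar F_{jj}=1$ and $\bar F_{jl}=0$ for $l>j$.
Similarly, $z_i(g\xi)$ is a polynomial in $(z,av)$.
Its reduction describes the action on $Z$, which is triangular by (c).
Thus (ii) and (iii) hold for $x'$.

Finally, $\bar v_{j_0}=\bar w_{j_0}$ does not lie in $k[\bar z]=\cO(Z)$.
By faithfully flat descent, its two pullbacks to $X_k\times_ZX_k$ are different.
Hence $E(x')\subsetneq E(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{valuation}]
The scheme $X_k\times X_k$ is noetherian.
By Proposition \ref{next}, some chart is therefore a frame.
This proves $(*)$, and with it the theorem in finite rank.

In general, $V$ is the filtered union of its intersections $V_\alpha$ with the finitely generated subfields of its fraction field.
These are valuation rings of finite rank, and each map $\Spec V\to\Spec V_\alpha$ is surjective.
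For large $\alpha$, the group $G$, the scheme $X$ and the action come from smooth affine objects $G_\alpha$ and $X_\alpha$ over $V_\alpha$.
The fibers of $X_\alpha$ are nonempty and homogeneous, since this can be checked after a field extension.

It remains to arrange that $G_\alpha$ is fiberwise split.
Let $S_\alpha$ be the set of points of $\Spec V$ at whose image the fiber of $G_\alpha$ is an affine space.
It is constructible, because $\Spec V_\alpha$ is finite.
The sets $S_\alpha$ increase with $\alpha$.
They cover $\Spec V$, because an isomorphism of a fiber of $G$ with an affine space is defined at some finite stage.
By compactness of the constructible topology, $S_\alpha=\Spec V$ for some $\alpha$.
Then $G_\alpha$ is fiberwise split by Lazard's theorem, and the case of finite rank applies.
\end{proof}

\section{Applications and an example}

\subsection{Normal bases and blow-ups}
We first combine the results of Sections 3 and 4.

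\begin{Cor}\label{normal}
Let $R$ be a normal noetherian domain of characteristic $p$.
Every fiberwise split $R$-group is Zariski locally an affine space if and only if $\dim R\leq1$.
\end{Cor}
\begin{proof}
If $\dim R\leq1$, each local ring of $R$ is a field or a discrete valuation ring.
Apply \cite{W2} or Theorem \ref{valuation}, and spread out the isomorphism.
If $\dim R\geq2$, there is a prime of height two, and Theorem \ref{general} applies.
\end{proof}

\begin{Cor}\label{blowup}
Let $R$ be a noetherian domain, and let $X$ be a homogeneous space under a fiberwise split $R$-group.
There is a projective birational morphism $S'\to\Spec R$, with $S'$ integral, such that $X_{S'}$ is Zariski locally an affine space over $S'$.
\end{Cor}
\begin{proof}
Let $V$ be a valuation ring of the fraction field $K$ of $R$ which contains $R$.
By Theorem \ref{valuation}, $X$ becomes an affine space over some finitely generated $R$-subalgebra of $V$.
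The space of all such $V$ is quasi-compact (\cite[VI, \S 17, Theorem 40]{ZS}).
So there are finitely many of these subalgebras, $R_1,\dots,R_r$, such that every $V$ contains one of them.

Let $t_1,\dots,t_N\in K$ be a list containing generators of each $R_i$.
Let $S'$ be the closure of the point $(t_1,\dots,t_N)$ in $(\mathbb{P}^1_R)^N$.
Each point of $S'$ is the center of some $V$.
If $V\supset R_i$, then the generators of $R_i$ are regular at that point.
A neighborhood of the point therefore maps to $\Spec R_i$, and $X$ is an affine space over this neighborhood.
\end{proof}

\subsection{Modules over the ring of additive polynomials}
The groups of Section 3 also give a counterexample in linear algebra.

\begin{Cor}\label{module}
Let $R$ be a noetherian $\Fp$-algebra of dimension at least two, and put $\Lambda=R\{\tau\}$.
There is a left $\Lambda$-module $M$ which is not free and satisfies $M\oplus\Lambda\cong\Lambda^3$.
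Moreover, the group $G$ of Theorem \ref{general} satisfies $G\times\Ga\cong\Ga^3$.
\end{Cor}
\begin{proof}
Let $F:\Ga^3\to\Ga$ be the right side of \eqref{G} minus $w$.
It is given by the row
\[
(a_1,a_2,a_3)=\bigl(\tau,\ y+cx^{p^2-p}\tau,\ \lambda\tau^{j+1}-1\bigr)\in\Lambda^3.
\]
Put $I=\sum a_i\Lambda$.
Over $R[1/x]$ we have $F=\Phi(s,t)/x^p-w$, so $F$ has the additive section given by $s=t=0$ and $w=-T$.
Replacing $T$ by $x^mT$ for large $m$ shows that $x^m\in I$.
Now $x^m\Lambda$ is a two-sided ideal, and $a_3$ is a unit modulo it because $\lambda\in xR$.
Hence $I=\Lambda$.

It follows that $F$ has an additive section over $R$, so $G\times\Ga\cong\Ga^3$.
It also follows that the module $M=\Lambda^3/\Lambda(a_1,a_2,a_3)$ satisfies $M\oplus\Lambda\cong\Lambda^3$.
If $M$ were free, its rank would be two, as one sees by reducing modulo $\tau$.
But $G(R')=\operatorname{Hom}_\Lambda(M,R')$ for every $R$-algebra $R'$, with $\tau$ acting on $R'$ as the $p$-th power map.
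We would obtain $G\cong\Ga^2$, contrary to Theorem \ref{general}.
\end{proof}

\begin{Exa}\label{plane}
Take $R=\Fp[x,y]$ and $c=x$ in Section \ref{construction}. Then
\[
h_2=-y^{p-2}w^p+xy^{p^2-p-2}w^{p^2},\qquad
y^2(h_2-h_3)=x^{p+1}y^{p^3-p^2-p}w^{p^3}.
\]
So we may take $j=2$, $q=p^3$ and $\lambda=xy^{p^3-p^2-p}$.
Equation \eqref{G} becomes the equation of Theorem \ref{introA}.

Let $k$ be any field of characteristic $p$, and apply Proposition \ref{criterion} to the ring $k[[x,y]]$ itself.
There is one absolute value.
Its value group is $2^{\mathbb{Z}}$, and $|x|=|y|=|c|=1/2$.
The first two conditions of \eqref{conditions} are clear, and the third says that $p>2-1/p$.
Hence $G$ is not an affine plane over $k[[x,y]]$.
With Lemma \ref{fibers}, this proves Theorem \ref{introA}.
In particular, $G$ is not an affine plane over any \'etale neighborhood of the origin.
\end{Exa}

\begin{Rmk}
We note two limits of these results.
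\begin{itemize}
\item[(1)] The group of Example \ref{plane} becomes $\Ga^2$ over the finite flat extension $\Fp[x^{1/p},y^{1/p}]$.
Indeed, its equation becomes $w=yu+z_1^p$ after an additive substitution in $z$.
So the example does not rule out local triviality for the flat topology.
\item[(2)] The construction of Section 3 uses $p=0$ in the base.
We do not decide whether fiberwise split groups over a regular base of mixed characteristic, such as $\mathbb{Z}_p[[y]]$, are locally affine spaces.
Corollary \ref{blowup} shows that they become so after a blow-up.
\end{itemize}
\end{Rmk}

\end{document}
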